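\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question}{Question}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Wandering domains on the torus]{Smooth diffeomorphisms of the torus with wandering domains and minimal rotation factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^\infty$ diffeomorphisms of the two-torus that are semi-conjugate to a minimal translation and have a wandering domain. Any non-separating plane continuum can be made a fibre of the semi-conjugacy. The maps can be taken in any Denjoy--Carleman class whose weights outgrow the analytic ones, quasi-analytic classes included.
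\end{abstract}

\maketitle

\section{Introduction}

In \cite{denjoy}, Denjoy proved that a $C^2$ circle diffeomorphism with irrational rotation number has no wandering interval, and that a $C^1$ one may have some. In \cite{mcs1,mcs2}, McSwiggen constructed diffeomorphisms of $\T^d$, of class $C^{d+1-\epsilon}$, that are semi-conjugate to a minimal translation and have a wandering domain. Norton and Sullivan \cite{NS} asked whether more smoothness restores Denjoy's theorem on $\T^2$. They ruled out wandering domains under geometric restrictions on their iterates, and Navas \cite{navas} and Merenkov \cite{merenkov} obtained further results of this kind for round domains. In the other direction, Wang and Zhang \cite{WZ} in class $C^\infty$, then Wang and Yang \cite{WY} in class $C^\omega$, showed that the semi-conjugacy need not be injective. Their examples preserve area, so they have no wandering domain. To our knowledge, it has remained open whether a wandering domain can occur on $\T^2$ in class $C^3$ or higher. We show that it can.

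\begin{theorem}\label{thm:main}
For every $d\geq 2$, there exists a $C^\infty$ diffeomorphism of $\T^d$ that is semi-conjugate to a minimal translation of $\T^d$ and has a wandering domain.
\end{theorem}

Both the shape of the domain and the regularity can be prescribed. The terms used below are defined in section~\ref{sec:term}.

\begin{theorem}\label{thm:precise}
Let $K\subset(-\frac12,\frac12)^2$ be a continuum that does not separate the plane. Let $(M_k)_{k\geq0}$ be positive numbers with $(M_k/k!)^{1/k}\to+\infty$. There exist a diffeomorphism $f$ of $\T^2$, a continuous map $h:\T^2\to\T^2$, both homotopic to the identity, and a minimal translation $t$ such that:
\begin{itemize}
\item $h\circ f=t\circ h$,
\item $K$ is a fibre of $h$,
\item $f$ and $f^{-1}$ are of class $C\{M\}$.
\end{itemize}
\end{theorem}

The sets $f^k(K)$, $k\in\Z$, are then fibres over distinct points. So every component of the interior of $K$ is a wandering domain. It can be a round disk, or a disk bounded by a pseudo circle.

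\medskip\noindent\textbf{Remark.} We do not obtain real analytic examples. The last section explains where the method stops.

\section{The new ingredient}

\subsection{The tool}

We start from the method by which Ch\'eritat \cite{cheritat} produced a relatively compact Siegel disk bounded by a pseudo circle. His map is an infinite composition $\cdots\circ G_2\circ G_1$. Each factor is the time $1/q$ of a vector field, obtained by pulling back a constant field through a tower of \emph{renormalizations}. Each renormalization is made to follow a prescribed picture by applying Runge's theorem to a logarithm of its derivative. This gives no estimate on the size of the field, and none is needed, because $q$ is chosen afterwards. We will choose our renormalizations in the same way, using only the simplest case of the approximation theorem:

\begin{theorem*}[Runge, Weierstrass]
Every continuous function $\R/\Z\to\R$ is a uniform limit of functions that extend holomorphically to all of $\C/\Z$ and are real on $\R/\Z$.
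\end{theorem*}

There is an obstacle. If $q$ is free to be huge, some iterates of the limit map are close to the identity, and nothing wanders. To avoid this, the time $1/q_n$ of the $n$-th factor will be imposed: $q_n$ will be the period of the previous approximation. We must therefore make this period huge without enlarging the next field.

On the torus there is room for this. The $n$-th field will almost vanish along a family of closed curves, which we call a \emph{gate}. Narrowing the gate makes the period $q_{n+1}$ as large as we like, while the field stays bounded. The $(n+1)$-st field runs along the gate, and it stays bounded too. So the $(n+1)$-st factor can be made as close to the identity as we like. Then the two directions exchange their roles.

\subsection{Comments on the sources}

Limits of periodic maps go back to Anosov and Katok \cite{AK}. The version with commuting flows used in \cite{cheritat} builds on work of P\'erez-Marco. Gates are familiar from parabolic implosion. Letting two directions take turns is the idea behind Yoccoz's counterexample to the Denjoy--Koksma property in dimension two \cite{yoccoz}. Accumulating a small perturbation along a long orbit to get a prescribed return map is the principle of \cite{turaev} and \cite{BGH}. Smooth surface diffeomorphisms with non-trivial wandering domains are known near homoclinic tangencies \cite{CV}, but those maps have periodic points.

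\section{Terminology}\label{sec:term}

We write $\T^d=\R^d/\Z^d$. A translation is \emph{minimal} if its orbits are dense. A map $f$ is \emph{semi-conjugate} to $t$ if $h\circ f=t\circ h$ for some continuous $h$ homotopic to the identity. A \emph{wandering domain} is a non-empty connected open set whose iterates are pairwise disjoint. A \emph{continuum} is a non-empty compact connected set.

On $\R^2$ we use the norm $|(x,y)|=\max(|x|,|y|)$ and the associated operator norm. The standard basis is $(e_1,e_2)$, and $T_v$ is the translation by $v$. A map of $\R^2$ is \emph{equivariant} if it commutes with $T_z$ for all $z\in\Z^2$.

For a smooth $\Z^2$-periodic map $u$, let
\[\|u\|_M=\sup_{\beta}\ \sup_{p\in\R^2}\frac{|\partial^\beta u(p)|}{M_{|\beta|}}.\]
A torus map with an equivariant lift $F$ is \emph{of class $C\{M\}$} if $\|F-\id\|_M<\infty$. The weights $M_k=(k!)^s$, $s>1$, give Gevrey classes. The weights $M_k=k!\log^k(k+e)$ give a quasi-analytic class, which contains no bump function.

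By Cauchy's inequalities and the assumption on $(M_k)$, for every $\rho>0$ there is a constant $C_\rho$ such that
\begin{equation}\label{eq:cauchy}
\|u\|_M\leq C_\rho\sup_{|\operatorname{Im}p|<\rho}|u(p)|
\end{equation}
for every periodic $u$ holomorphic on $\{|\operatorname{Im}p|<\rho\}\subset\C^2$.

\section{The construction}

\subsection{Working in the universal cover of $\T^2$}

We will construct an equivariant diffeomorphism $F$ of $\R^2$, an equivariant continuous map $H$ and a vector $\alpha$ such that $H\circ F=H+\alpha$ and $K$ is a fibre of $H$. The maps $f$, $h$ and $t$ are the projections of $F$, $H$ and $T_\alpha$.

Two kinds of functions of one variable will be used. A \emph{profile} is a function
\[b(x)=\cos^2(\pi x)\,e^{w(x)},\]
where $w$ is entire, $1$-periodic and real on $\R$. To a profile we associate
\[\tau^\epsilon(x)=\int_0^x\frac{ds}{b(s)+\epsilon}.\]
For $\epsilon>0$ this is an increasing analytic diffeomorphism of $\R$, and $\tau^\epsilon(x+1)=\tau^\epsilon(x)+\tau^\epsilon(1)$. As $\epsilon$ goes from $0$ to $+\infty$, the number $\tau^\epsilon(1)$ decreases continuously from $+\infty$ to $0$. The function $\tau^0$ is an increasing homeomorphism from $(-\frac12,\frac12)$ onto $\R$. On this interval, $\tau^\epsilon\to\tau^0$ locally uniformly as $\epsilon\to0$.

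For $\eta\in[0,1)$, an \emph{$\eta$-shift} is an entire function $\sigma$, real on $\R$, with
\[\sigma(y+1)=\sigma(y)+\eta\qquad\text{and}\qquad|\sigma(y)-\eta y|\leq2\quad(y\in\R).\]

\subsection{The objects}\label{subsec:objects}

At level $n$ we will have:
\begin{itemize}
\item a real analytic diffeomorphism $\Phi_n$ of $\R^2$,
\item an invertible integer matrix $L_n$ with $\Phi_n(p+z)=\Phi_n(p)+L_nz$ for all $z\in\Z^2$,
\item a vector $\lambda_n\in\Z^2$ whose class generates the group $\Z^2/L_n\Z^2$.
\end{itemize}
The order of this group is $q_n=|\det L_n|$. Let $r_n,s_n\in\{0,\ldots,q_n-1\}$ be defined by $e_1\equiv r_n\lambda_n$ and $e_2\equiv s_n\lambda_n$ modulo $L_n\Z^2$. Let
\[F_n=\Phi_n^{-1}\circ T_{\lambda_n}\circ\Phi_n,\qquad H_n=L_n^{-1}\Phi_n,\qquad\alpha_n=L_n^{-1}\lambda_n.\]
The diffeomorphisms $F_n$ and $H_n$ are equivariant, and $H_n\circ F_n=H_n+\alpha_n$. We start with $\Phi_0=\id$, $L_0=\id$ and $\lambda_0=0$.

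To pass to level $n+1$, set $\eta_n=s_n/q_n$. We need a profile $b_n$, an $\eta_n$-shift $\sigma_n$ and an integer $m_n\geq5$. Let
\[\mu_n=m_n-r_n/q_n\geq4.\]
Let $\tau_n^\epsilon$ be the functions associated to $b_n$. Define $\epsilon_n>0$ by $\tau_n^{\epsilon_n}(1)=\mu_n$, and write $\tau_n=\tau_n^{\epsilon_n}$. Note that $\epsilon_n\to0$ as $m_n\to+\infty$. We always take $m_n$ large enough that $\epsilon_n\leq1$. The $n$-th \emph{renormalization} and its linear part are
\[R_n(x,y)=\big(y,\ \tau_n(x)-\sigma_n(y)\big),\qquad A_n(x,y)=(y,\ \mu_nx-\eta_ny).\]
The map $R_n$ is an analytic diffeomorphism, and $R_n(p+z)=R_n(p)+A_nz$ for $z\in\Z^2$. We set
\[\Phi_{n+1}=R_n\circ\Phi_n,\qquad L_{n+1}=A_nL_n,\qquad\lambda_{n+1}=A_n\lambda_n+e_2/q_n.\]

\begin{lemma}\label{lem:lattice}
The matrix $L_{n+1}$ and the vector $\lambda_{n+1}$ have integer entries, and $\lambda_{n+1}$ generates $\Z^2/L_{n+1}\Z^2$. Moreover $q_{n+1}=\mu_nq_n$.
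\end{lemma}

\begin{proof}
For $z=(z_1,z_2)\in\Z^2$ let $\chi(z)=r_nz_1+s_nz_2$, so that $z\equiv\chi(z)\lambda_n$ modulo $L_n\Z^2$. Thus $\chi(z)\equiv0$ modulo $q_n$ for $z\in L_n\Z^2$, and $\chi(\lambda_n)\equiv1$ modulo $q_n$. By the definition of $A_n$,
\[A_nz+\chi(z)\,e_2/q_n=(z_2,\ m_nz_1)\in\Z^2.\]
It follows that $L_{n+1}\Z^2\subset\Z^2$ and $\lambda_{n+1}\in\Z^2$.

Let $\Gamma$ be the group generated by $L_{n+1}\Z^2$ and $\lambda_{n+1}$. It contains the vector $q_n\lambda_{n+1}-A_n(q_n\lambda_n)=e_2$. It also contains
\[A_n(e_2-s_n\lambda_n)+s_n\lambda_{n+1}=A_ne_2+s_ne_2/q_n=e_1.\]
So $\Gamma=\Z^2$. Finally, $|\det A_n|=\mu_n$.
\end{proof}

Let $X_n=\Phi_{n+1}^*\partial_y$, and let $G_n$ be the time $1/q_n$ of the flow of $X_n$. In the coordinates $\Phi_{n+1}$, the map $F_n$ is the translation by $A_n\lambda_n$ and $G_n$ is the translation by $e_2/q_n$. Hence
\[F_{n+1}=G_n\circ F_n=G_n\circ\cdots\circ G_0.\]

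We can write $\Phi_n=(x_n,x_{n+1})$, where $x_0,x_1$ are the standard coordinates of $\R^2$ and
\begin{equation}\label{eq:rec}
x_{n+2}=\tau_n(x_n)-\sigma_n(x_{n+1}).
\end{equation}

The order of the choices is essential. We first choose $b_0$. Then for $n=0,1,2,\ldots$ we choose
\[\sigma_n,\quad\text{then }b_{n+1},\quad\text{and only then }m_n.\]

\subsection{Ensuring convergence}\label{subsec:conv}

\begin{lemma}\label{lem:conv}
Assume that all choices have been made up to and including $b_{n+1}$. There is a constant $C$ such that, whatever $m_n$ and the later choices are,
\[\|F_{n+2}-F_{n+1}\|_M+\|F_{n+2}^{-1}-F_{n+1}^{-1}\|_M\leq C/q_{n+1}.\]
\end{lemma}

\begin{proof}
The derivative of $R_n$ sends $(u,v)$ to $(v,\ \tau_n'(x)u-\sigma_n'(y)v)$, and $1/\tau_n'=b_n+\epsilon_n$. Therefore
\[R_n^*\partial_y=(b_n(x)+\epsilon_n)\,\partial_x,\qquad
R_n^*\big(a(x)\,\partial_x\big)=a(y)\Big((b_n(x)+\epsilon_n)\,\sigma_n'(y)\,\partial_x+\partial_y\Big)\]
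for any function $a$. For real parameters $\epsilon,\epsilon'$, consider the vector fields
\begin{align*}
X^{\epsilon}&=\Phi_n^*\Big((b_n(x)+\epsilon)\,\partial_x\Big),\\
Y^{\epsilon,\epsilon'}&=\Phi_n^*\Big((b_{n+1}(y)+\epsilon')\big((b_n(x)+\epsilon)\,\sigma_n'(y)\,\partial_x+\partial_y\big)\Big).
\end{align*}
They are $\Z^2$-periodic, they are real analytic in the point and the parameters, and they involve only objects that are already fixed. The formulas above, used at levels $n$ and $n+1$, give $X_n=X^{\epsilon_n}$ and $X_{n+1}=Y^{\epsilon_n,\epsilon_{n+1}}$. Let
\[\mathcal F_{\epsilon,\epsilon',\theta}=\exp\big(\theta\,Y^{\epsilon,\epsilon'}\big)\circ\exp\big(X^\epsilon/q_n\big)\circ F_n.\]
For $(\epsilon,\epsilon')=(\epsilon_n,\epsilon_{n+1})$, this map is $F_{n+1}$ when $\theta=0$, and it is $F_{n+2}$ when $\theta=1/q_{n+1}$.

The map $\mathcal F_{\epsilon,\epsilon',\theta}(p)$ is equivariant in $p$ and real analytic in all its variables. Since $\T^2\times[0,1]^3$ is compact, there is $\rho>0$ such that it extends holomorphically to $|\operatorname{Im}p|<\rho$ for all parameters in $[0,1]^3$, with $\partial_\theta\mathcal F$ uniformly bounded there. The same holds for the inverse map. We conclude by \eqref{eq:cauchy}.
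\end{proof}

Since $q_{n+1}\geq m_n-1$, every large enough $m_n$ satisfies
\begin{equation}\label{eq:star}
C/q_{n+1}\leq2^{-n},
\end{equation}
where $C$ is the constant of the lemma. Assume this holds for all $n$. The maps $F_1^{\pm1}-\id$ are analytic and periodic, so they have finite norm. Hence $F_n$ and $F_n^{-1}$ converge, with all their derivatives, to an equivariant diffeomorphism $F$ and to its inverse, and $\|F^{\pm1}-\id\|_M<\infty$.

\subsection{Ensuring a minimal factor}\label{subsec:factor}

This part needs no further condition.

\begin{lemma}\label{lem:factor}
Assume \eqref{eq:star} for all $n$. The maps $H_n$ converge uniformly to an equivariant map $H$, the vectors $\alpha_n$ converge to a vector $\alpha$, and $H\circ F=H+\alpha$. Moreover:
\begin{enumerate}
\item\label{it:min} the translation by $\alpha$ is minimal on $\T^2$;
\item\label{it:bdd} if the sequence $x_n(p)-x_n(p')$ is bounded, then $H(p)=H(p')$;
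\item\label{it:16} if $H(p)=H(p')$, then $|x_n(p)-x_n(p')|\leq16$ for all $n$;
\item\label{it:conn} the fibres of $H$ are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $A_n^{-1}(x,y)=\big((y+\eta_nx)/\mu_n,\ x\big)$, with $\mu_n\geq4$ and $0\leq\eta_n<1$. So $\|A_n^{-1}\|\leq1$ and $\|A_n^{-1}A_{n+1}^{-1}\|\leq\frac12$. Consequently
\begin{equation}\label{eq:contr}
\|L_nL_{n+j}^{-1}\|=\|A_n^{-1}\cdots A_{n+j-1}^{-1}\|\leq2^{-\lfloor j/2\rfloor}\qquad(j\geq0).
\end{equation}
In particular $\|L_n^{-1}\|\leq2^{-\lfloor n/2\rfloor}$.

Since $\tau_n$ is increasing and vanishes at $0$, we have $|\tau_n(x)-\mu_nx|\leq\mu_n$. So $R_n-A_n$ has the form $(0,E_n)$ with $|E_n|\leq\mu_n+2$. Thus $A_n^{-1}R_n-\id=(E_n/\mu_n,0)$ is bounded by $2$. Now
\[H_{n+1}-H_n=L_n^{-1}\,(A_n^{-1}R_n-\id)\circ\Phi_n.\]
By \eqref{eq:contr}, $H_n$ converges uniformly to a map $H$, and
\begin{equation}\label{eq:8}
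|L_nH-\Phi_n|\leq\sum_{j\geq0}2\cdot2^{-\lfloor j/2\rfloor}=8.
\end{equation}
Similarly, $\alpha_{n+1}-\alpha_n=L_{n+1}^{-1}e_2/q_n$, so $\alpha_n$ converges. Passing to the limit in $H_n\circ F_n=H_n+\alpha_n$ gives $H\circ F=H+\alpha$.

\eqref{it:min} The points $k\alpha_n+z$, with $0\leq k<q_n$ and $z\in\Z^2$, make up the lattice $L_n^{-1}\Z^2$. Every point of the plane is within $\|L_n^{-1}\|$ of this lattice. The sequence $q_j$ is increasing, so for these values of $k$,
\[|k\alpha-k\alpha_n|\leq\sum_{j\geq n}\|L_{j+1}^{-1}\|.\]
Both bounds tend to $0$ as $n\to\infty$. Hence the multiples of $\alpha$ are dense in $\T^2$.

\eqref{it:bdd} In this case $H_n(p)-H_n(p')=L_n^{-1}(\Phi_n(p)-\Phi_n(p'))$ tends to $0$.

\eqref{it:16} This follows from \eqref{eq:8}.

\eqref{it:conn} Let $E=H^{-1}(v)$ and $d_n=\sup|H-H_n|$. The set $\{|H_n-v|\leq d_n\}$ is connected, because $H_n$ is a homeomorphism. It contains $E$ and is contained in $\{|H-v|\leq2d_n\}$. Since $H$ is proper, it lies in any given neighborhood of $E$ when $n$ is large. So $E$ is connected.
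\end{proof}

\subsection{Following a prescribed picture}

Here is where the approximation theorem enters.

\begin{lemma}\label{lem:runge}
Let $0<c<\frac12$, $\delta>0$ and $\eta\in[0,1)$.
\begin{enumerate}
\item If $\hat\tau$ is a $C^1$ function on $[-c,c]$ with $\hat\tau(0)=0$ and $\hat\tau'>0$, there is a profile such that $|\tau^0-\hat\tau|<\delta$ on $[-c,c]$.
\item If $\hat\sigma:[-c,c]\to[-1,1]$ is continuous, there is an $\eta$-shift $\sigma$ such that $|\sigma-\hat\sigma|<\delta$ on $[-c,c]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, extend $-\log\big(\hat\tau'(x)\cos^2(\pi x)\big)$ from $[-c,c]$ to a continuous $1$-periodic function. Take for $w$ a close enough entire periodic approximation. Then $1/b$ is uniformly close to $\hat\tau'$ on $[-c,c]$.

For the second point, the function $\hat\sigma(y)-\eta y$ is bounded by $\frac32$ on $[-c,c]$. Extend it to a continuous $1$-periodic function with the same bound. Approximate it within $\min(\delta,\frac12)$ by an entire periodic function, and add $\eta y$.
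\end{proof}

\subsection{Non-separating continua}

The pictures to be followed come from polynomial \emph{shears}, i.e.\ maps of the form $(x-P(y),y)$ or $(x,y-P(x))$ with $P$ a real polynomial. We use the following known fact; see \cite{turaev}, and \cite{andersen} for the complex version.

\begin{theorem*}
Every $C^\infty$ diffeomorphism of $\R^2$ that preserves area and orientation is a locally uniform limit of compositions of shears.
\end{theorem*}

We recall why. Such a map is the time one of a time-dependent Hamiltonian flow. On compact sets, the Hamiltonian can be approximated by polynomials, and a polynomial is a linear combination of powers of linear forms. The flow of a power of a linear form consists of shears, up to conjugacy in $SL_2(\R)$, and $SL_2(\R)$ is generated by shears. Euler's method then gives the approximation.

\begin{lemma}\label{lem:shears}
Let $K'$ be a continuum that does not separate the plane, and let $B'$ be a compact neighborhood of $K'$. There exist $\ell\geq2$, real polynomials $P_0,\ldots,P_{\ell-1}$ and $0<\rho_1<\rho_2$ with the following property. If $\xi_0,\xi_1$ are the standard coordinates and $\xi_{i+2}=\xi_i-P_i(\xi_{i+1})$, then
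\[|(\xi_\ell,\xi_{\ell+1})|<\rho_1\ \text{ on }K',\qquad|(\xi_\ell,\xi_{\ell+1})|>\rho_2\ \text{ on }\partial B'.\]
\end{lemma}

\begin{proof}
The set $K'$ is the intersection of a nested sequence of smooth closed disks. If it is not a point, use the level curves of the Riemann map of its complement in the sphere. So there are smooth closed disks $D,D'$ with
\[K'\subset D\subset\operatorname{int}D',\qquad D'\subset\operatorname{int}B'.\]
Choose $\rho$ such that $4\rho^2$ lies strictly between their areas. Choose smooth closed disks $Q,Q'$, with the same areas as $D,D'$ respectively, such that
\[Q\subset\{|p|<\rho\},\qquad\{|p|\leq\rho\}\subset\operatorname{int}Q'.\]

Some compactly supported diffeomorphism of the plane sends $(D,D')$ to $(Q,Q')$. The pull-back of the area form differs from the area form by $d\gamma$, where $\gamma$ is a compactly supported $1$-form with zero integral on $\partial D$ and on $\partial D'$. After subtracting an exact form, $\gamma$ restricts to zero on both circles. Moser's isotopy \cite{moser} then preserves them. We get a diffeomorphism $g$, preserving area and orientation, that sends $(D,D')$ to $(Q,Q')$.

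We have $|g|<\rho$ on $K'$ and $|g|>\rho$ on $\partial B'$. By compactness, these inequalities hold with some $\rho_1<\rho<\rho_2$ in place of $\rho$. They persist when $g$ is replaced by a close enough composition of shears. Finally, each shear is a composition of two maps of the form $(x,y)\mapsto(y,x-P(y))$, one of which has $P=0$.
\end{proof}

\subsection{The core of the construction}\label{subsec:core}

By Lemma~\ref{lem:factor}, the set $K$ will lie in one fibre if the functions $x_n$ stay bounded on it. To keep other points out of that fibre, we first use several levels to bring $K$ into a small square while the boundary of a given neighborhood stays outside. We then use two levels to cut along the sides of the square.

Say that the construction is \emph{ready at level $n$} if $\Phi_n$ and $b_n$ have been fixed and
\[|x_n|<\tfrac12,\qquad|x_{n+1}|<\tfrac12,\qquad|\tau_n^0(x_n)|<\tfrac12\qquad\text{on }K.\]
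The next choices to be made are then $\sigma_n$, $b_{n+1}$ and $m_n$.

\begin{lemma}\label{lem:core}
Assume that the construction is ready at level $n$, and let $W$ be a neighborhood of $K$. There exist a compact neighborhood $B\subset W$ of $K$, an integer $N>n$ and choices of $\sigma_k,b_{k+1},m_k$ for $n\leq k\leq N$ such that:
\begin{enumerate}
\item\label{c:1} condition \eqref{eq:star} holds for these $k$, and $m_n$ exceeds any number given in advance;
\item\label{c:2} $|x_k|<\frac12$ on $K$ for $n\leq k\leq N+2$;
\item\label{c:3} the construction is ready at level $N+1$;
\item\label{c:4} provided $m_{N+1}$ is large enough, every $p\in\partial B$ satisfies $|\tau_k(x_k(p))|>35$ for $k=N$ or for $k=N+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The picture.} Choose a compact neighborhood $B\subset W$ of $K$ and $c<\frac12$ such that $|x_n|$, $|x_{n+1}|$ and $|\tau_n^0(x_n)|$ are less than $c$ on $B$. Let
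\[\xi_0=x_{n+1},\qquad\xi_1=\tau_n^0(x_n).\]
The map $(\xi_0,\xi_1)$ is a homeomorphism from $\{|x_n|<\frac12\}$ onto $\R^2$. By Alexander duality, the image of $K$ does not separate the plane. Apply Lemma~\ref{lem:shears} to the images of $K$ and $B$, and regard the resulting $\xi_i$ as functions on $B$. Choose $\kappa>0$ so small that $\kappa\rho_2<c$ and that, on $B$,
\[\kappa|\xi_i|<c\quad(2\leq i\leq\ell+1),\qquad\kappa|P_i(\xi_{i+1})|<1\quad(0\leq i<\ell).\]
Let $\kappa_0=\kappa_1=1$, and $\kappa_i=\kappa$ for $i\geq2$. Let $N=n+1+\ell$. Define model functions on $[-c,c]$ as follows.
\begin{itemize}
\item $\hat\tau_n=\tau_n^0$ and $\hat\sigma_n=0$.
\item For $0\leq i<\ell$, let $\hat\tau_{n+1+i}(x)=\kappa x/\kappa_i$. Let $\hat\sigma_{n+1+i}(y)$ be $\kappa P_i(y/\kappa_{i+1})$, truncated so that its values lie in $[-1,1]$.
\item $\hat\tau_N=\hat\tau_{N+1}$ is an odd $C^1$ function with positive derivative, equal to $\frac14$ at $\kappa\rho_1$ and to $36$ at $\kappa\rho_2$. We take $\hat\sigma_N=0$.
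\end{itemize}
Starting from $\hat x_n=x_n$ and $\hat x_{n+1}=x_{n+1}$, run the recursion \eqref{eq:rec} on $B$ with the model functions. By induction on $i$ we get
\[\hat x_{n+1+i}=\kappa_i\xi_i\qquad(0\leq i\leq\ell+1).\]
So the functions $\hat x_n,\ldots,\hat x_{N+1}$ map $B$ into $(-c,c)$. Moreover $|(\hat x_N,\hat x_{N+1})|$ is less than $\kappa\rho_1$ on $K$ and greater than $\kappa\rho_2$ on $\partial B$.

\emph{The choices.} Let $0<\delta<\frac1{12}$. For $k=n,\ldots,N$ in turn, proceed as follows.
\begin{itemize}
\item By Lemma~\ref{lem:runge}, choose an $\eta_k$-shift $\sigma_k$ with $|\sigma_k-\hat\sigma_k|<\delta$ on $[-c,c]$.
\item By the same lemma, choose $b_{k+1}$ with $|\tau_{k+1}^0-\hat\tau_{k+1}|<\delta$ on $[-c,c]$.
\item Choose $m_k$ so large that $|\tau_k-\tau_k^0|<\delta$ on $[-c,c]$ and that point \eqref{c:1} holds.
\end{itemize}
Then $|\tau_k-\hat\tau_k|<2\delta$ on $[-c,c]$ for $n\leq k\leq N$.

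\emph{The verification.} The model functions are uniformly continuous, and they were fixed before $\delta$. By induction on $k\leq N+1$, the function $x_k$ tends to $\hat x_k$ uniformly on $B$ as $\delta\to0$, however the choices above are made. So for $\delta$ small enough, $|x_k|<c$ on $B$ for $n\leq k\leq N+1$, and
\[|(x_N,x_{N+1})|<\kappa\rho_1\ \text{ on }K,\qquad|(x_N,x_{N+1})|>\kappa\rho_2\ \text{ on }\partial B.\]
On $K$ we then have
\[|x_{N+2}|\leq\tfrac14+3\delta<\tfrac12,\qquad|\tau_{N+1}^0(x_{N+1})|\leq\tfrac14+\delta<\tfrac12.\]
This proves \eqref{c:2} and \eqref{c:3}.

Both $|\tau_N(\pm\kappa\rho_2)|$ and $|\tau_{N+1}^0(\pm\kappa\rho_2)|$ exceed $35$. So does $|\tau_{N+1}(\pm\kappa\rho_2)|$ when $m_{N+1}$ is large enough. Since $\tau_N$ and $\tau_{N+1}$ are increasing and vanish at $0$, point \eqref{c:4} follows.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
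Let $b_0(x)=a\cos^2(\pi x)$, so that $\tau_0^0(x)=\tan(\pi x)/(\pi a)$. For $a$ large, the construction is ready at level $0$.

Apply Lemma~\ref{lem:core} repeatedly, taking for $W$ at the $j$-th application the $1/j$-neighborhood of $K$. Call $B_j$ the resulting compact set. Each application leaves a lower bound on the next integer $m_{N+1}$, by point \eqref{c:4}. The following application meets this bound, by point \eqref{c:1}.

Condition \eqref{eq:star} holds for all $n$. So sections~\ref{subsec:conv} and~\ref{subsec:factor} provide $F$, $H$ and $\alpha$, with the required regularity and with $T_\alpha$ minimal on $\T^2$. It remains to see that $K$ is a fibre of $H$.

We have $|x_k|<\frac12$ on $K$ for all $k$. By Lemma~\ref{lem:factor}\,\eqref{it:bdd}, $K$ is contained in a fibre $E$. Let $p\in E$. By Lemma~\ref{lem:factor}\,\eqref{it:16}, $|x_k(p)|<16.5$ for all $k$. By \eqref{eq:rec} and the definition of a shift,
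\[|\tau_k(x_k(p))|\leq|x_{k+2}(p)|+|x_{k+1}(p)|+2<35\qquad\text{for all }k.\]
So $E$ does not meet $\partial B_j$. But $E$ is connected and contains $K$, hence $E\subset B_j$. This holds for every $j$, so $E=K$. Since $H$ is equivariant, the projection of $K$ is a fibre of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d=2$, apply Theorem~\ref{thm:precise} to a closed disk $K$. The points $t^k(h(K))$ are distinct, so the interior $D$ of $K$ is a wandering domain. For $d>2$, take the product of $f$ with a translation $t'$ of $\T^{d-2}$ chosen so that $t\times t'$ is minimal. The semi-conjugacy is $h\times\id$, and $D\times\T^{d-2}$ wanders.
\end{proof}

\section{Conclusion}

The integers $m_n$ are only subject to lower bounds, so $F$ can be made as close to $F_1$ as we wish. The map $F_1$ is the time one of $(a\cos^2(\pi x)+\epsilon_0)\,\partial_x$, and $a$ can be small if $K$ lies close to the line $x=0$. Hence there are examples with a wandering disk in every $C^\infty$ neighborhood of the identity.

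There is no conflict with the results of \cite{NS,navas,merenkov}. Even when $K$ is round, its iterates are flattened against the gates, and their geometry is unbounded.

Three things are not achieved here. First, we control one orbit of fibres of $h$, and we do not claim that the other fibres are points, as they are in Denjoy's examples on the circle. Second, we have no upper bound on the $m_n$, so we do not prescribe the rotation vector; in particular the Diophantine case is untouched.

Third, the limit is not shown to be analytic. In \cite{cheritat}, all the fields are entire. Our profiles and shifts are entire, but $\tau_n$ is singular at the complex zeros of $b_n+\epsilon_n$, and some of these approach the real line as the gate narrows. The field $X_{n+1}$ does not see these singularities, which is why the construction converges. The field $X_{n+2}$ does see them, so the complex neighborhoods in Lemma~\ref{lem:conv} shrink. Any weight that outgrows the analytic ones absorbs this loss, but the analytic weights do not.

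\begin{question}
Can a real analytic diffeomorphism of $\T^2$ that is semi-conjugate to a minimal translation have a wandering domain?
\end{question}

\end{document}
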